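\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{The angles of Gaussian primes have bounded gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The angles of the Gaussian primes of norm at most $X$ have mean spacing of order $(\log X)/X$, and two distinct angles are never closer than $1/X$. In this article, we prove that this lower bound is attained up to a constant. More generally, for every $m$ there are $m$ such angles in an arc of length $O_m(1/X)$. The same argument shows that there is an integer $h\ge1$ such that $n^2+h^2$ is a product of exactly two primes for infinitely many $n$, and that the set of such $h$ has positive lower density. The proof runs the Maynard--Tao sieve on $\SL_2(\Z)$. The necessary level of distribution comes from an estimate for roots of quadratic congruences to prime moduli, which we obtain by applying Burgess' method along a Farey dissection of the plane.
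\end{abstract}

\section{Introduction and statement of results}

A prime $p\equiv1\pmod 4$ is the norm of two prime ideals of $\Z[i]$. Such a \emph{split} prime ideal $\mathfrak p=(a+bi)$ has a well-defined angle $\theta_{\mathfrak p}=\arg(a+bi)\in\R/\frac{\pi}{2}\Z$. Hecke \cite{Hecke} proved that these angles are uniformly distributed, and much work has since gone into finding them in short arcs. For primes of norm at most $X$, Ricci \cite{Ricci} obtained an asymptotic formula in all arcs of length $X^{-3/10+\eps}$, and Harman and Lewis \cite{HL} found prime angles in somewhat shorter arcs. Huang, Liu and Rudnick \cite{HLR} treated almost all arcs of length $X^{-3/5+\eps}$. Under the Generalized Riemann Hypothesis, almost all arcs of length $(\log X)^{2+\eps}/X$ contain a prime angle, by work of Parzanchevski and Sarnak \cite{PS} and of Rudnick and Waxman \cite{RW}. For products of a few Gaussian primes in very short arcs, see \cite{JT}.

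All these arcs are longer than the mean spacing, which is $(\frac\pi2+o(1))(\log X)/X$. Below that scale, the most basic statistic is the \emph{minimal gap}
\[
G(X):=\min\{|\theta_{\mathfrak p}-\theta_{\mathfrak p'}|:\ \mathfrak p\ne\mathfrak p'\text{ split, of norm at most }X\},
\]
with distances measured in $\R/\frac\pi2\Z$. Rudnick and Waxman \cite[Section 2]{RW} observed that the angles repel each other, because a lattice triangle has area at least $1/2$. Their bound and the pigeonhole principle give
\begin{equation}\label{trivial}
\frac1X\le G(X)\ll\frac{\log X}{X}.
\end{equation}
Deciding where $G(X)$ lies in this range is the angular analogue of the problem of small gaps between primes. In $\Z$, Goldston, Pintz and Y\i ld\i r\i m \cite{GPY} found gaps of size $o(\log X)$, and bounded gaps were found by Zhang \cite{Zhang} and by Maynard \cite{Maynard} and Tao. The Maynard--Tao theorem is known in $\Z[i]$ as well \cite{CHLPT}. However, primes at bounded distance are only guaranteed to have angles within $O(X^{-1/2})$ of each other, which says nothing about \eqref{trivial}. As far as we know, even $G(X)=o((\log X)/X)$ has not been proved before.

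Our main result determines the order of $G(X)$.

\begin{thm}\label{main_thm}
For every $m\ge2$ there is a constant $C_m$ with the following property. For all large $X$, there are at least $X^{1-o(1)}$ sets of $m$ split prime ideals with norms in $(X,2X]$ whose angles lie in an arc of length $C_m/X$. In particular,
\[
G(X)\asymp \frac1X .
\]
\end{thm}

If $\pi_1,\pi_2$ are Gaussian primes as in Theorem \ref{main_thm} with nearly equal arguments, then $\overline{\pi_1}\pi_2=n+ih$ with $h$ bounded and non-zero. This connects the problem to the factorization of the polynomials $n^2+h^2$. Iwaniec \cite{Iwaniec} proved that $n^2+1$ has \emph{at most} two prime factors infinitely often, and Lemke Oliver \cite{LO} treated general irreducible quadratic polynomials without a fixed divisor. Because of the parity problem, these arguments do not tell whether one or two prime factors occur. We obtain \emph{exactly} two.

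\begin{thm}\label{E2_thm}
Let $\mathcal D$ be the set of integers $h\ge1$ such that, for every $\eta>0$, there are infinitely many $n$ with
\[
n^2+h^2=p_1p_2,\qquad p_1,p_2\text{ prime},\quad p_1<p_2<(1+\eta)p_1 .
\]
Then $\mathcal D$ is non-empty. More precisely, there is an absolute constant $K$ such that any $K$ distinct integers include two whose difference lies in $\mathcal D$. Consequently, $\mathcal D$ has bounded gaps and positive lower density.
\end{thm}

We are not aware of an earlier proof that some irreducible quadratic polynomial in one variable, without a fixed divisor, represents infinitely many products of exactly two primes. For recent work on primes and the M\"obius function on average over quadratic polynomials, see \cite{GMPP}.

\subsubsection*{Remarks on the theorems and related works}

As with bounded gaps in $\Z$, the method does not identify any particular element of $\mathcal D$, and it does not decide whether $1\in\mathcal D$. Nor does it determine the distribution of the gaps at the scale of the mean spacing. We have not tried to optimize any constant.

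The objects being sifted are matrices in $\SL_2(\Z)$, as in the affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS}. Producing almost primes in that setting requires the distribution of all matrices in residue classes. The Maynard--Tao method also requires the distribution of those matrices in which one row is a Gaussian prime. Most of this article is devoted to that question.

\subsection{Roots of quadratic congruences to prime moduli}

A Gaussian prime of norm $p$ has only boundedly many completions to a matrix in $\SL_2(\Z)$ of comparable size. Their residue classes are governed by the roots of $\nu^2+1\equiv0\pmod p$, and we control them by the following estimate.

\begin{thm}[Weyl sums over roots]\label{weyl_thm}
Let $\delta=10^{-7}$. For $1\le q\le X^{\delta}$, $(a,q)=1$ and $1\le|\ell|\le X^\delta$ we have
\[
\sum_{\substack{p\le X\\ p\equiv a\ (q)}}\log p\sum_{\substack{\nu\bmod p\\ \nu^2+1\equiv0\ (p)}}e\Big(\frac{\ell\,\overline q\,\nu}{p}\Big)\ll X^{1-\delta}.
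\]
\end{thm}

For $q=1$ and fixed $\ell$, the bound $o(X)$ is the theorem of Duke, Friedlander and Iwaniec \cite{DFI}. It was extended to positive discriminants by T\'oth \cite{Toth}; see Grimmelt and Merikoski \cite{GM} for uniformity in the discriminant. A bound of the form $o(X)$ does not suffice for us, since we have to sum over a power of $X$ many moduli. Our proof of Theorem \ref{weyl_thm} uses Weil's bounds and no automorphic forms.

\section{Proof strategy and notation}

Let $\gamma\in\SL_2(\Z)$ have rows $v$ and $z$ of length about $\sqrt X$, and let $t_1,\dots,t_k$ be fixed integers. Any two of the vectors $v+t_jz$ have bounded determinant, so their directions agree up to $O(1/X)$. It is therefore enough to make $m$ of the $k$ numbers $|v+t_jz|^2$ prime. We weight each $\gamma$ by a Maynard--Tao sieve weight attached to these numbers. The main terms are computed in Section \ref{sec_sieve}. In Section \ref{sec_main}, Poisson summation reduces the error terms to Theorem \ref{weyl_thm} and the Bombieri--Vinogradov theorem. Any positive level of distribution will do, since $k$ may be taken large.

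Theorem \ref{weyl_thm} is proved in Section \ref{sec_roots}. After a combinatorial decomposition of the primes, the modulus is a product $mN$, and we need cancellation in a sum over $m\le M$ for fixed $N$. It is essential to allow $M$ to be smaller than $N$ by a power, because otherwise products of two primes of equal size cannot be separated from the primes.

A root modulo $mN$ consists of a root $\rho$ modulo $N$ and a root modulo $m$, and the latter corresponds to a matrix $\gamma$ whose bottom row has squared length $m$. Up to harmless factors, the summand is an additive character modulo $N$ evaluated at the M\"obius transform $\gamma(-\rho)$. We now dissect the plane into Farey cones. This factors $\gamma=g\sigma$, where $\sigma$ records the cone and $g$ the position inside it. The points $\sigma(-\rho)$ are essentially distinct, and there are many more than $N^{1/2}$ of them. H\"older's inequality and Weil's bound then show that the short sum over $g$ cancels for most $\sigma$. This last step is the device of Burgess \cite{Burgess}, which was applied to Kloosterman fractions by Friedlander and Iwaniec \cite{FI}.

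\subsubsection*{Notation}

We write $e(x)=e^{2\pi ix}$. In a fraction, $\overline x$ denotes an inverse of $x$ modulo the denominator. The letter $p$ always denotes a prime, $\chi$ is the non-principal character modulo $4$, and $\mu,\varphi,\tau,\omega$ have their usual meanings. Implied constants may depend on $\eps>0$, which is arbitrarily small and may change from line to line.

Let $\Gamma=\SL_2(\Z)$ and $U=\mat1101$. For $\gamma=\mat abcd\in\Gamma$ put
\[
n(\gamma)=c^2+d^2,\qquad \nu(\gamma)=ac+bd,
\]
so that $\nu(\gamma)^2+1=n(\gamma)(a^2+b^2)$ and $\nu(U\gamma)=\nu(\gamma)+n(\gamma)$. Since the discriminant $-4$ has class number one, each pair $(n,\nu)$ with $n\ge1$ and $n\mid\nu^2+1$ comes from exactly four matrices. Thus each root of $\nu^2+1$ modulo $n$ corresponds to four primitive vectors $z\in\Z^2$ with $|z|^2=n$. A \emph{completion} of $z$ is a matrix $\gamma_z\in\Gamma$ with bottom row $z$; it is unique up to left multiplication by powers of $U$. Sums over $z$ always run over primitive vectors. A function on $\Gamma$ is \emph{$r$-periodic} if it factors through $\SL_2(\Z/r\Z)$. Finally,
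\begin{equation}\label{Qdef}
Q_\gamma(t):=|(1,t)\gamma|^2=\frac{(\nu(\gamma)+t\,n(\gamma))^2+1}{n(\gamma)} .
\end{equation}

\section{Sieve estimate}\label{sec_sieve}

Fix a set $\mathcal H=\{t_1,\dots,t_k\}$ of $k\ge2$ integers which is \emph{admissible}, meaning that it misses a residue class modulo every prime. In this section we replace $\Gamma$ by the probability space $\prod_p\SL_2(\F_p)$. We write $\E$ for the expectation with respect to the product of the uniform measures. We write $\E_j$ for the expectation when each factor is conditioned on $p\nmid Q_\gamma(t_j)$. For a smooth, compactly supported $F:[0,\infty)\to\R$ and a parameter $R$, let
\[
\lambda_F(t)=\lambda_F(t;\gamma):=\sum_{d\mid Q_\gamma(t)}\mu(d)F\Big(\frac{\log d}{\log R}\Big).
\]
As only squarefree $d$ occur, this is defined both on $\Gamma$ and on the product space. The next lemma adapts the computation in \cite[Section 4]{Polymath} to our local densities.

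\begin{lem}\label{sieve_lem}
There is a constant $\mathfrak S=\mathfrak S(\mathcal H)>0$ such that, for fixed $F_l,G_l$ and $R\to\infty$,
\begin{align*}
\E\prod_{l=1}^k\lambda_{F_l}(t_l)\lambda_{G_l}(t_l)&=\frac{1}{(\log R)^{k}}\Big(\mathfrak S\prod_{l=1}^k\int_0^\infty F_l'G_l'+o(1)\Big),\\
\E_j\prod_{l\ne j}\lambda_{F_l}(t_l)\lambda_{G_l}(t_l)&=\frac{1}{(\log R)^{k-1}}\Big(\frac{3\mathfrak S}{2\pi}\prod_{l\ne j}\int_0^\infty F_l'G_l'+o(1)\Big).
\end{align*}
\end{lem}

\begin{proof}
The form $x^2+y^2$ has $1+\chi(p)$ isotropic lines over $\F_p$, and $p\mid Q_\gamma(t)$ means that $(1,t)\gamma$ lies on one of them. The group $\SL_2(\F_p)$ acts doubly transitively on the $p+1$ lines. Hence $p\mid Q_\gamma(t)$ has probability $(1+\chi(p))/(p+1)$, and for $t\not\equiv t'\pmod p$ the probability that $p$ divides both $Q_\gamma(t)$ and $Q_\gamma(t')$ is $O(p^{-2})$. Let $\beta_p$ be the probability that $p$ divides none of the $Q_\gamma(t_l)$. By admissibility, at least two lines contain none of the vectors $(1,t_l)$. Therefore $\beta_p>0$.

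For $x\ge0$ write $F_l(x)=\int_\R f_l(u)e^{-(1+iu)x}\,du$ with $f_l$ rapidly decreasing, and define $g_l$ from $G_l$ in the same way. With $s_l=(1+iu_l)/\log R$ and $s_l'=(1+iu_l')/\log R$, the first expectation equals
\[
\int_{\R^{2k}}\prod_l f_l(u_l)g_l(u_l')\prod_pE_p\,d\mathbf u\,d\mathbf u',\qquad
E_p=\E\prod_{l:\ p\mid Q_\gamma(t_l)}(1-p^{-s_l})(1-p^{-s_l'}).
\]
Uniformly for non-negative real parts, we have
\begin{equation}\label{local}
E_p=1-\frac{1+\chi(p)}{p}\sum_l\big(p^{-s_l}+p^{-s_l'}-p^{-s_l-s_l'}\big)+O_{\mathcal H}(p^{-2}).
\end{equation}
The expansion converges absolutely and the Euler product is $\ll(\log R)^{O(1)}$. We may thus restrict to $|u_l|,|u_l'|\le\sqrt{\log R}$. Let $\zeta_*(s)=\zeta(s)L(s,\chi)$. By \eqref{local},
\[
\prod_pE_p=B(\mathbf s,\mathbf s')\prod_l\frac{\zeta_*(1+s_l+s_l')}{\zeta_*(1+s_l)\zeta_*(1+s_l')},
\]
where $B$ is an Euler product that converges absolutely and uniformly for non-negative real parts. In particular, $B$ is continuous, and
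\[
B(0,0)=\prod_p\beta_p\zeta_p^k>0,\qquad \zeta_p:=\Big(1-\frac1p\Big)^{-1}\Big(1-\frac{\chi(p)}p\Big)^{-1}.
\]
Now use $\zeta_*(1+s)\sim\pi/(4s)$ as $s\to0$, together with
\[
\iint f_l(u)g_l(u')\frac{(1+iu)(1+iu')}{2+iu+iu'}\,du\,du'=\int_0^\infty F_l'G_l'.
\]
This gives the first formula with $\mathfrak S=(4/\pi)^kB(0,0)$.

For $\E_j$, the expansion \eqref{local} holds with the index $j$ omitted. The number $\beta_p$ is replaced by $\beta_p/\alpha_p$, where $\alpha_p=(p-\chi(p))/(p+1)$ is the probability that $p\nmid Q_\gamma(t_j)$. Since $\alpha_p\zeta_p=(1-p^{-2})^{-1}$, the constant $\mathfrak S$ is multiplied by $\frac\pi4\cdot\frac6{\pi^2}=\frac3{2\pi}$.
\end{proof}

We also need Maynard's solution of the associated variational problem.

\begin{prop}[{\cite[Proposition 4.3]{Maynard}}]\label{maynard_prop}
For all large $k$ there is a square-integrable $f$, supported on the simplex $\{\mathbf x\in[0,\infty)^k:x_1+\dots+x_k\le1\}$, such that
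\[
\sum_{j=1}^kJ_j(f)>\frac{\log k}{2}\,I(f),\qquad\text{where}\quad I(f)=\int f^2,\quad J_j(f)=\int\Big(\int f\,dx_j\Big)^2\prod_{l\ne j}dx_l .
\]
\end{prop}

Both $I$ and $J_j$ are continuous on $L^2$ of the simplex. We may therefore take $f$ to be a finite linear combination of products of smooth functions of one variable, with each product supported in a box inside the simplex. Integrating each factor, we can write
\begin{equation}\label{tensor}
f(\mathbf x)=\sum_\alpha c_\alpha\prod_{l=1}^kF_{\alpha,l}'(x_l),
\end{equation}
where each product $\prod_lF_{\alpha,l}(x_l)$, as a function on $[0,\infty)^k$, is supported on the simplex.

\section{Roots of quadratic congruences to prime moduli}\label{sec_roots}

\subsection{Prerequisites - Exponential sums}

We use two forms of Weil's bound. Kloosterman sums satisfy $|S(j,\ell;c)|\le\tau(c)(j,\ell,c)^{1/2}c^{1/2}$, see \cite[Corollary 11.12]{IK}. Further, let $f\in\F_p(x)$ have at least one and at most twelve poles on the projective line, all of them simple. Then
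\begin{equation}\label{weil}
\sum_{x\in\mathbb P^1(\F_p),\ f(x)\ne\infty}e(f(x)/p)\ll\sqrt p
\end{equation}
with an absolute constant, see \cite{Bombieri}.

The following lemma is Hooley's argument \cite{Hooley} with a periodic weight inserted.

\begin{lem}\label{hooley_lem}
Let $\psi$ be $r$-periodic with $|\psi|\le1$, and let $\ell\ne0$ be an integer. Suppose that $F(\gamma)=\psi(\gamma)\,e\big(\frac{\ell\nu(\gamma)}{r\,n(\gamma)}\big)$ satisfies $F(U\gamma)=F(\gamma)$. Then, for $M\ge2$,
\[
\sum_{|z|^2\le M}F(\gamma_z)\ll r^3|\ell|\,M^{3/4}(rM)^\eps .
\]
\end{lem}

\begin{proof}
Write $z=(c,d)$ and discard the two vectors with $c=0$. We have
\[
\frac{\nu(\gamma)}{n(\gamma)}=\frac ac-\frac{d}{c\,|z|^2}.
\]
Replacing the left-hand side by $a/c$ costs $O(|\ell|\log^2M)$ in total. We treat $c>0$, the case $c<0$ being the same.

Split the vectors into at most $r^2$ classes modulo $r$. For each class fix a matrix $\mat{a_0}{b_0}{c_0}{d_0}\in\SL_2(\Z/r\Z)$ with that bottom row, and choose the completions congruent to it. This makes $\psi$ constant and determines $a$ modulo $rc$. For fixed $c$, the pairs $(a,d)$ that occur are the solutions of
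\[
ad\equiv1+b_0c\pmod{rc},\qquad a\equiv a_0,\quad d\equiv d_0\pmod r,
\]
and each $d$ has at most one $a$ modulo $rc$.

Write $rc=r_1c_1$ with $r_1=r\,(c,r^\infty)$. For any $j$, the complete sum of $e((\ell a+jd)/(rc))$ over these solutions factors into a sum of at most $r_1$ terms and a Kloosterman sum modulo $c_1$. It is therefore $\ll r_1|\ell|^{1/2}c^{1/2+\eps}$. The variable $d$ runs over an interval of length $O(\sqrt M)$, so completing the sum costs a factor $O(\sqrt M c^{-1}\log(2rc))$. The lemma now follows from
\[
\sum_{c\le\sqrt M}(c,r^\infty)c^{-1/2}\ll M^{1/4}\,\#\{f\le\sqrt M:f\mid r^\infty\}\ll M^{1/4}(rM)^\eps.\qedhere
\]
\end{proof}

\subsection{Burgess' method on Farey cones}

\begin{lem}[Key Lemma]\label{key_lem}
Let $N$ be squarefree, let $\rho^2+1\equiv0\pmod N$, and let $M\ge\max(2,N^{5/6})$. There are completions $\gamma_z$, depending only on $N$ and satisfying $|\nu(\gamma_z)|\le|z|^2$, with the following property. For all $\kappa\in\Z$, all $M'\le M$ and all $r$-periodic $\psi$ with $|\psi|\le1$,
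\[
\sum_{\substack{|z|^2\le M'\\(|z|^2,N)=1}}\psi(\gamma_z)\,e\bigg(\frac{\kappa\,(\rho-\nu(\gamma_z))\,\overline{|z|^2}}{N}\bigg)\ll r^3(\kappa,N)\,M^{1+\eps}N^{-1/600}.
\]
\end{lem}

\begin{proof}
Put $Y=N^{1/3}$, $Z=N^{1/600}$ and $H=Z\sqrt M/Y$, and note that $H\ge N^{1/12}$.

\medskip\noindent\emph{Step 1: The phase is a M\"obius transformation.}
The group $\Gamma$ acts on $\mathbb P:=\prod_{p\mid N}\mathbb P^1(\F_p)$ by $\gamma x=(ax+b)/(cx+d)$. Define $\mathcal K(x)=e(-\kappa x/N)$ for $x\in\Z/N\Z\subseteq\mathbb P$, and $\mathcal K(x)=0$ if some component of $x$ is $\infty$. From $\rho^2\equiv-1$ and $ad-bc=1$ we get
\[
\rho-\nu(\gamma)\equiv(a\rho-b)(d+c\rho),\qquad n(\gamma)\equiv(d-c\rho)(d+c\rho)\pmod N.
\]
Hence the exponential in the lemma equals $\mathcal K(\gamma_zx_0)$, where $x_0=-\rho$.

We detect the coprimality condition by $\sum_{f\mid(|z|^2,N)}\mu(f)$. The terms with $f>Z$ contribute $O(M^{1+\eps}/Z)$. For $f\le Z$, we absorb the condition $f\mid|z|^2$ into $\psi$. It remains to bound
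\[
S=\sum_{|z|^2\le M'}\psi(\gamma_z)\mathcal K(\gamma_zx_0),
\]
where $\psi$ now has a period $r'\le rZ$.

\medskip\noindent\emph{Step 2: Farey cones.}
List the primitive vectors of length at most $Y$ in counterclockwise order, and let $z',z''$ be consecutive. The triangle $0,z',z''$ contains no further lattice point, so the matrix $\sigma$ with rows $z',z''$ lies in $\Gamma$. Also $\langle z',z''\rangle\ge0$ and $|z'+z''|>Y$.

Every primitive $z$ with $|z|>Y$ lies in the interior of exactly one such cone, and then $z=sz'+tz''$ with coprime $s,t\ge1$. Choose $g_{s,t}=\mat abst\in\Gamma$ with $1\le a\le s$ and $0\le b<t$, and set
\[
\gamma_z=g_{s,t}\,\sigma .
\]
The top row $az'+bz''$ is no longer than $z$, so $|\nu(\gamma_z)|\le|z|^2$. For $|z|\le Y$ we choose any completion satisfying this inequality. These vectors contribute $O(Y^2)=O(M/Z)$ to $S$.

If $|z|^2\le M$, then $s\le\sqrt M/|z'|$ and $t\le\sqrt M/|z''|$. The longer of $z',z''$ has length exceeding $Y/2$. Thus the cones with an edge shorter than $Y/Z$ contribute
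\[
\ll\sum_{0<|z'|<Y/Z}\frac{M}{|z'|\,Y}\ll\frac MZ .
\]
Let $\mathcal G$ be the set of matrices $\sigma$ of the remaining cones. We have $\#\mathcal G\ll Y^2$, and $s,t\le H$ in these cones.

For fixed $\sigma$ and $s$, the condition $|z|^2\le M'$ confines $t$ to an interval. We detect it by a Fourier integral over $\vartheta\in[0,1]$, whose kernel is at most $\min(H,\|\vartheta\|^{-1})$ for all $\sigma$ and $s$. We also split $\mathcal G$ into at most $(rZ)^3$ classes modulo $r'$. On each class, $\psi(g_{s,t}\sigma)$ depends only on $s$ and $t$. This gives
\begin{equation}\label{S_bound}
S\ll\frac MZ+(rZ)^3M^\eps\sum_{s\le H}\ \sup_{|c_t|\le1}\ \sum_{x\in\mathbb P}A(x)|V(x)|,
\end{equation}
where
\[
A(x)=\#\{\sigma\in\mathcal G:\sigma x_0=x\},\qquad V(x)=\sum_{\substack{t\le H\\(t,s)=1}}c_t\,\mathcal K(g_{s,t}x).
\]

\medskip\noindent\emph{Step 3: The points $\sigma x_0$ rarely coincide.}
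We claim that
\begin{equation}\label{energy}
\sum_xA(x)^2\ll ZY^2N^\eps .
\end{equation}
This is a lattice point count of the kind used by Sarnak and Xue \cite{SX}. The left-hand side counts pairs $(\sigma,\beta)$ with $\sigma,\sigma\beta\in\mathcal G$ and $\beta x_0=x_0$. For $\beta=\mat abcd$, the last condition reads $(a-d)x_0+(b+c)\equiv0\pmod N$. It implies that $N$ divides $P:=(a-d)^2+(b+c)^2$. Moreover,
\[
\|\beta\|^2:=a^2+b^2+c^2+d^2=P+2,\qquad (a+d)^2+(b-c)^2=P+4 .
\]
By the divisor bound for sums of two squares, there are $\ll(D^2/N+1)D^\eps$ such $\beta$ with $D\le\|\beta\|<2D$. Only $1\le D\le2Y^2$ can occur.

Fix such a $\beta$. The bottom row $z''$ of $\sigma$ satisfies $|z''|\le Y$ and $|z''\beta|\le Y$. It therefore lies in a symmetric convex region of area $O(Y^2/D)$. If this region contains two independent lattice vectors, it contains $O(Y^2/D)$ lattice points. Otherwise it contains at most two primitive vectors. In either case there are $O(Y^2/D)$ choices for $z''$. As $|z''|\ge Y/Z$, there are then $O(Z)$ choices for the top row. Summing over dyadic $D$ gives the bound $ZN^\eps(Y^4/N+Y^2)$. Since $Y^2\le N$, this proves \eqref{energy}.

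\medskip\noindent\emph{Step 4: The twelfth moment.}
Expanding the power, we have
\[
\sum_{x\in\mathbb P}|V(x)|^{12}\le\sum_{t_1,\dots,t_{12}}\bigg|\sum_{x\in\mathbb P}\prod_{j=1}^6\mathcal K(g_{s,t_j}x)\,\overline{\mathcal K(g_{s,t_{j+6}}x)}\bigg| .
\]
There are $O(H^6)$ tuples in which every value is repeated, and they contribute $O(H^6N^{1+\eps})$. In any other tuple some entry, say $t_1$, differs from all the others.

The inner sum factors over the primes $p\mid N$. The factor at $p$ is an exponential sum whose phase is a unit multiple of $\kappa\sum_j\pm g_{s,t_j}x$, taken over the $x$ at which every $g_{s,t_j}x$ is finite. The function $x\mapsto g_{s,t}x$ has a single pole, which is simple and lies at $[-t:s]$. If $p\nmid\kappa s\prod_{j>1}(t_j-t_1)$, then the pole belonging to $t_1$ cannot cancel, and the factor is $O(\sqrt p)$ by \eqref{weil}. For the other primes we use the trivial bound. Thus the inner sum is
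\[
\ll N^{1/2+\eps}(\kappa,N)(s,N)\prod_{j>1}(t_j-t_1,N).
\]
Since $\sum_{1\le t\le H}(t,N)\le H\tau(N)$ and $H^6\ge N^{1/2}$, we conclude that
\begin{equation}\label{moment}
\sum_{x\in\mathbb P}|V(x)|^{12}\ll(\kappa,N)(s,N)\,H^{12}N^{1/2+\eps}.
\end{equation}

\medskip\noindent\emph{Step 5: Conclusion.}
By H\"older's inequality, \eqref{energy} and \eqref{moment},
\[
\sum_xA|V|\le\Big(\sum_xA\Big)^{5/6}\Big(\sum_xA^2\Big)^{1/12}\Big(\sum_x|V|^{12}\Big)^{1/12}\ll(\kappa,N)(s,N)\,ZY^{11/6}HN^{1/24+\eps}.
\]
Here $Y^{11/6}N^{1/24}=Y^2N^{-1/72}$. We insert this in \eqref{S_bound}, sum over $s$, and use $Y^2H^2=Z^2M$. The result is
\[
S\ll\frac MZ+r^3(\kappa,N)\,Z^6M^{1+\eps}N^{-1/72}.
\]
Since $Z^6N^{-1/72}\le Z^{-1}$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{weyl_thm}}

From now on let $Z=X^{10^{-6}}$, so that $q,|\ell|\le Z$. We may assume that $X$ is large. Define
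\[
W(n)=\mu^2(n)\sum_{\substack{\nu\bmod n\\\nu^2+1\equiv0\ (n)}}e\Big(\frac{\ell\,\overline q\,\nu}{n}\Big)\quad\text{if }n\equiv a\pmod q,
\]
and $W(n)=0$ otherwise. Then $|W(n)|\le\tau(n)$, and the sum in the theorem is $\sum_{n\le X}\Lambda(n)W(n)$.

Let $m,N,q$ be pairwise coprime. Suppose that $\nu\equiv\nu_0\pmod m$ and $\nu\equiv\rho\pmod N$, where $|\nu_0|\le m$. The Chinese Remainder Theorem and the reciprocity relation
\[
\frac{\overline{qN}}{m}+\frac{\overline{qm}}{N}+\frac{\overline{mN}}{q}\equiv\frac1{qmN}\pmod1
\]
give
\begin{equation}\label{recip}
e\Big(\frac{\ell\,\overline q\,\nu}{mN}\Big)=e\Big(\frac{\ell\,\overline q\,(\rho-\nu_0)\,\overline m}{N}\Big)\,e\Big(-\frac{\ell\,\nu_0\,\overline{mN}}{q}\Big)+O\Big(\frac ZN\Big).
\end{equation}
We apply this with $m=|z|^2$ and $\nu_0=\nu(\gamma_z)$. The second factor on the right is then a $q$-periodic function of $\gamma_z$.

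\begin{lem}[Type I sums]\label{typeI}
For $N\le X^{0.53}$ and $M'\le X/N$, we have $\sum_{m\le M'}W(mN)\ll X^{1+\eps}/(NZ)$.
\end{lem}

\begin{proof}
We may assume that $N$ is squarefree and coprime to $q$, and restrict to $(m,N)=1$. Write $\mu^2(m)=\sum_{f^2\mid m}\mu(f)$. The terms with $f>Z$ contribute $O(X^{1+\eps}/(NZ))$. Fix $f\le Z$.

Suppose first that $N\le X^{1/100}$. The congruence and divisibility conditions on $n=mN$ are periodic modulo $r=qN^2f^2$, and
\[
e\Big(\frac{\ell\,\overline q\,\nu}{n}\Big)=e\Big(-\frac{\ell\,\nu\,\overline n}{q}\Big)\,e\Big(\frac{\ell N^2f^2\,\nu}{rn}\Big).
\]
Lemma \ref{hooley_lem} bounds the sum by $N^8Z^{12}X^{3/4+\eps}$. After summation over $f$ this is $O(X^{0.84})$, which suffices.

Now suppose that $N>X^{1/100}$. Then $M:=X/N\ge N^{5/6}$. For each of the at most $\tau(N)$ roots $\rho$ modulo $N$, we apply \eqref{recip} and Lemma \ref{key_lem}, with $r=qf^2\le Z^3$ and $(\kappa,N)=(\ell,N)\le Z$. Summing over $f$, we obtain
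\[
\ll MX^\eps\big(Z^{11}X^{-1/60000}+Z^2/N\big)\ll MX^\eps/Z.\qedhere
\]
\end{proof}

\begin{lem}[Type II sums]\label{typeII}
Let $X^{1/100}\le N_0\le X^{0.36}$ and $|\alpha_m|,|\beta_N|\le1$. Then
\[
\sum_{N_0<N\le2N_0}\ \sum_{m\le X/N}\alpha_m\beta_NW(mN)\ll X^{1+\eps}Z^{-1/2}.
\]
\end{lem}

\begin{proof}
We may assume that $\beta_N$ is supported on squarefree $N$ coprime to $q$. Put $M=X/N_0$. For a primitive $z$ with $|z|^2=m$ and a root $\rho$ modulo $N$, let $E(z;N,\rho)$ be the left-hand side of \eqref{recip} if
\[
mN\le X,\qquad(m,N)=1,\qquad mN\equiv a\pmod q,
\]
and let it be $0$ otherwise. It does not depend on the completion of $z$. By the Cauchy--Schwarz inequality, the squared modulus of our sum is
\begin{equation}\label{CS}
\ll M\sum_{|z|^2\le M}\Big|\sum_{N,\rho}\beta_NE(z;N,\rho)\Big|^2\le M\sum_{N_1,\rho_1}\sum_{N_2,\rho_2}\Big|\sum_{|z|^2\le M}E(z;N_1,\rho_1)\overline{E(z;N_2,\rho_2)}\Big| .
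\end{equation}
Let $g=(N_1,N_2)$. There are $O(N_0^2/Z)$ pairs with $g>Z$, and they contribute $O(X^{2+\eps}/Z)$.

Suppose that $g\le Z$, and put $N_*=N_1N_2/g^2$. This number is squarefree, and it satisfies $N_*\ge X^{1/100}$ and $M\ge N_*^{5/6}$. Let $\rho_*$ be the root modulo $N_*$ with $\rho_*\equiv\rho_j\pmod{N_j/g}$ for $j=1,2$. We use the completions that Lemma \ref{key_lem} provides for $N_*$. Apply \eqref{recip} to both factors, and split each character modulo $N_j$ into characters modulo $g$ and $N_j/g$. For $m\le X/\max(N_1,N_2)$ with $(m,N_*)=1$, this gives
\[
E(z;N_1,\rho_1)\overline{E(z;N_2,\rho_2)}=\psi(\gamma_z)\,e\Big(\frac{\kappa\,(\rho_*-\nu(\gamma_z))\,\overline m}{N_*}\Big)+O\Big(\frac Z{N_0}\Big).
\]
Here $\psi$ is $qg$-periodic with $|\psi|\le1$, and it includes the conditions on $m$ modulo $q$ and $g$. The integer $\kappa$ is $\ell$ times a unit modulo $N_*$. For all other $m$, the left-hand side vanishes.

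By Lemma \ref{key_lem}, the inner sum in \eqref{CS} is $\ll MX^\eps(Z^7X^{-1/60000}+Z/N_0)\ll MX^\eps/Z$. Hence \eqref{CS} is $O(X^{2+\eps}/Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl_thm}]
Heath-Brown's identity \cite{HB} states that, for $n\le X$,
\[
\Lambda(n)=\sum_{j=1}^3(-1)^{j-1}\binom3j\sum_{\substack{m_1\cdots m_jn_1\cdots n_j=n\\m_1,\dots,m_j\le X^{1/3}}}\mu(m_1)\cdots\mu(m_j)\log n_1 .
\]
Insert this into $\sum_{n\le X}\Lambda(n)W(n)$, and split each of the at most six variables into dyadic ranges $(M_l,2M_l]$. If $\prod_lM_l<X^{0.99}$, the trivial bound suffices. If some $M_l$ lies in $[X^{1/100},X^{0.36}]$, we apply Lemma \ref{typeII} and the divisor bound.

In the remaining case, at most two of the $M_l$ exceed $X^{0.36}$, and the others are below $X^{1/100}$. The largest is therefore at least $X^{0.475}$. The corresponding variable has weight $1$ or $\log$, and the product of the other variables is at most $X^{0.525}$. Thus Lemma \ref{typeI} applies, after partial summation. Altogether, the sum is $\ll X^{1+\eps}Z^{-1/2}\ll X^{1-\delta}$.
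\end{proof}

\section{Proof of Theorem \ref{main_thm}}\label{sec_main}

\subsection{A level of distribution}

Put $\theta=\delta/5$. For a fixed $\Phi\in C_c^\infty((0,\infty)\times\R)$, let
\[
\Phi_X(\gamma)=\Phi\Big(\frac{n(\gamma)}X,\frac{\nu(\gamma)}{n(\gamma)}\Big).
\]
Choose $C$ such that $\Phi(y,\xi)=0$ for $y\ge C$. With $q'=\operatorname{lcm}(4,q)$, define
\[
\Delta_q=\max_{x\le CX}\ \max_{(a,q')=1}\Big|\sum_{p\le x,\ p\equiv a\ (q')}\log p-\frac{x}{\varphi(q')}\Big| .
\]
The Bombieri--Vinogradov theorem \cite[Theorem 17.1]{IK}, the trivial bound $\Delta_q\ll X(\log X)/q$ and the Cauchy--Schwarz inequality show that, for all fixed $A,B>0$,
\begin{equation}\label{BV}
\sum_{q\le X^{1/3}}\mu^2(q)B^{\omega(q)}\Delta_q\ll X(\log X)^{-A}.
\end{equation}

\begin{lem}\label{level_lem}
Let $q\le X^\theta$ be squarefree, and let $\psi:\Gamma\to[0,1]$ depend only on the Gram matrix $\gamma\gamma^{\mathsf T}$ modulo $q$. Let $\E\psi$ be its mean on $\SL_2(\Z/q\Z)$, and let $\E^*\psi$ be its mean conditioned on $(n(\gamma),q)=1$. Then
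\begin{align}
\sum_{\gamma\in\Gamma}\psi(\gamma)\Phi_X(\gamma)&=\frac6\pi X\,\E\psi\iint\Phi+O(X^{1-\theta}),\label{level1}\\
\sum_{n(\gamma)\text{ prime}}\psi(\gamma)\Phi_X(\gamma)\log n(\gamma)&=4X\,\E^*\psi\iint\Phi+O\big(X^{1-\theta}+q\,\Delta_q\,\E^*\psi\big).\label{level2}
\end{align}
\end{lem}

\begin{proof}
Let $\widehat\Phi$ be the Fourier transform in the second variable. It decays rapidly, so in both applications of Poisson summation below we may discard the frequencies $|\ell|>X^{2\theta}$.

For \eqref{level1}, write $\gamma=U^j\gamma_z$ and apply Poisson summation in $j$. The sum becomes
\[
\sum_{\ell\in\Z}\sum_z\widehat\Phi\Big(\frac{|z|^2}X,\frac\ell q\Big)\psi_\ell(\gamma_z)\,e\Big(\frac{\ell\nu(\gamma_z)}{q|z|^2}\Big),\qquad\psi_\ell(\gamma)=\frac1q\sum_{j\bmod q}\psi(U^j\gamma)\,e\Big(\frac{\ell j}q\Big).
\]
By Lemma \ref{hooley_lem} and partial summation, the terms with $\ell\ne0$ contribute $O(X^{3/4+8\theta})$. The function $\psi_0$ depends only on $z$ modulo $q$. Let $L$ be the number of primitive classes in $(\Z/q\Z)^2$. By M\"obius inversion, each of them contains $6x/(\pi L)+O(\sqrt x\log x)$ primitive vectors with $|z|^2\le x$. Hence the term $\ell=0$ gives the main term, with error $O(q^2\sqrt X\log X)$.

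For \eqref{level2}, note that when $(n(\gamma),q)=1$, the Gram matrix modulo $q$ is determined by $n(\gamma)$ and $\nu(\gamma)$ modulo $q$. We then write $\psi(\gamma)=\psi(n,\nu)$. The sum equals
\[
4\sum_p\log p\sum_{\nu\in\Z,\ p\mid\nu^2+1}\psi(p,\nu)\,\Phi\Big(\frac pX,\frac\nu p\Big).
\]
Only primes $p\asymp X$ occur, and these do not divide $q$. Poisson summation modulo $pq$ turns the sum into
\[
\frac4q\sum_{\ell\in\Z}\ \sum_{b\bmod q}\ \sum_p\psi(p,b)\,e\Big(\frac{\ell b\,\overline p}{q}\Big)\widehat\Phi\Big(\frac pX,\frac\ell q\Big)\log p\sum_{\substack{\nu\bmod p\\\nu^2+1\equiv0\ (p)}}e\Big(\frac{\ell\,\overline q\,\nu}{p}\Big).
\]
Split the primes into classes $a$ modulo $q$. By Theorem \ref{weyl_thm} and partial summation, the terms with $\ell\ne0$ contribute $O(X^{3\theta+1-\delta})=O(X^{1-\theta})$.

For $\ell=0$, the innermost sum is $1+\chi(p)$. Since $\varphi(q')=2\varphi(q)$, this term equals
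\[
\Big(\frac{4X}{\varphi(q)}\iint\Phi+O(\Delta_q)\Big)\,\frac1q\sum_{\substack{a,b\bmod q\\(a,q)=1}}\psi(a,b).
\]
Over $\F_p$, the form $c^2+d^2$ takes each non-zero value equally often. For a given bottom row with $n\ne0$, the value of $\nu$ is uniformly distributed. Hence the double sum equals $q\varphi(q)\,\E^*\psi$, and \eqref{level2} follows.
\end{proof}

\subsection{Primes among nearly parallel vectors}

\begin{prop}\label{tuple_prop}
For every $m\ge2$ there is a $k$ with the following property. Let $\mathcal H$ be an admissible set of $k$ integers and let $\eta>0$. Then, as $X\to\infty$, there are at least $X^{1-o(1)}$ matrices $\gamma\in\Gamma$ such that
\begin{itemize}
\item[(i)] $\nu(\gamma)+t\,n(\gamma)>0$ and $X<Q_\gamma(t)\le(1+\eta)X$ for all $t\in\mathcal H$;
\item[(ii)] $Q_\gamma(t)$ is prime for at least $m$ elements $t\in\mathcal H$.
\end{itemize}
\end{prop}

\begin{proof}
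Choose $k$ so large that Proposition \ref{maynard_prop} holds and $\theta\log k>6m$. The open set
\[
\{(y,\xi):\ \xi+t>0\text{ and }1<y(\xi+t)^2<1+\eta\text{ for all }t\in\mathcal H\}
\]
is non-empty, as one sees by taking $\xi$ large. Let $\Phi\ge0$ be a non-zero smooth function with compact support in this set. By \eqref{Qdef}, for large $X$ every $\gamma$ with $\Phi_X(\gamma)\ne0$ satisfies (i). With $R=X^{\theta/3}$ and $f$ as in \eqref{tensor}, define
\[
w(\gamma)=\Big(\sum_\alpha c_\alpha\prod_{l=1}^k\lambda_{F_{\alpha,l}}(t_l;\gamma)\Big)^2
\]
and
\[
S_0=\sum_\gamma\Phi_X(\gamma)w(\gamma),\qquad S_j=\sum_{Q_\gamma(t_j)\text{ prime}}\Phi_X(\gamma)w(\gamma)\log Q_\gamma(t_j)\quad(1\le j\le k).
\]
By the divisor bound, $w(\gamma)\ll X^\eps$ whenever the entries of $\gamma$ are $O(\sqrt X)$.

Expanding the square expresses $w$ as a combination, with bounded coefficients, of the indicator functions $\psi$ of the events
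\[
\operatorname{lcm}(d_l,d_l')\mid Q_\gamma(t_l)\quad\text{for all }l.
\]
Each such $\psi$ depends only on the Gram matrix modulo the least common multiple $q$ of all the $d_l,d_l'$. This $q$ is squarefree and at most $R^2$, and each $q$ arises $O(4^{k\omega(q)})$ times. Applying \eqref{level1} term by term, we get
\[
S_0=\frac6\pi X\,\E w\iint\Phi+O(X^{1-\theta/4}).
\]
Put $c_0=\frac6\pi\mathfrak S\iint\Phi>0$. Lemma \ref{sieve_lem} now gives
\begin{equation}\label{S0}
S_0=\big(c_0I(f)+o(1)\big)\frac{X}{(\log R)^k}.
\end{equation}

In $S_j$ we substitute $\gamma'=\mat0{-1}1{t_j}\gamma$. Then $n(\gamma')=Q_\gamma(t_j)$ and $\nu(\gamma')=-\nu(\gamma)-t_jn(\gamma)$, while $n(\gamma)=(\nu(\gamma')^2+1)/n(\gamma')$. It follows that
\[
\Phi_X(\gamma)=\Phi^{(j)}_X(\gamma')+O(X^{-2}),\qquad\text{where}\quad\Phi^{(j)}(y,\xi)=\Phi(y\xi^2,-t_j-1/\xi).
\]
The error occurs for $O(X)$ matrices and is negligible. Extended by zero at $\xi=0$, the function $\Phi^{(j)}$ belongs to $C_c^\infty((0,\infty)\times\R)$. The change of variables has Jacobian $1$, so $\iint\Phi^{(j)}=\iint\Phi$.

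If $Q_\gamma(t_j)$ is a prime exceeding $R$, then $\lambda_{F_{\alpha,j}}(t_j;\gamma)=F_{\alpha,j}(0)$. We expand the other factors as before and apply \eqref{level2} in the variable $\gamma'$. Under our substitution, $\E^*$ becomes $\E_j$. Given $p\nmid Q_\gamma(t_j)$, the probability that $p\mid Q_\gamma(t_l)$ is at most $3/p$. Hence $q\,\E_j\psi\le3^{\omega(q)}$, and by \eqref{BV} the total error is $O(X(\log X)^{-A})$ for every $A$. Now use Lemma \ref{sieve_lem}, together with $F_{\alpha,j}(0)=-\int_0^\infty F_{\alpha,j}'$ and $4\cdot\frac3{2\pi}=\frac6\pi$. We obtain
\begin{equation}\label{Sj}
S_j=\big(c_0J_j(f)+o(1)\big)\frac{X}{(\log R)^{k-1}}.
\end{equation}

Let $P(\gamma)$ be the number of $t\in\mathcal H$ for which $Q_\gamma(t)$ is prime. On the support of $\Phi_X$ we have $\log Q_\gamma(t_j)\sim\log X$. Thus \eqref{S0} and \eqref{Sj} yield
\[
\sum_\gamma\Phi_X(\gamma)w(\gamma)\big(P(\gamma)-(m-1)\big)=c_0\Big(\frac\theta3\sum_{j=1}^kJ_j(f)-(m-1)I(f)+o(1)\Big)\frac X{(\log R)^k}.
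\]
By the choice of $k$, this is $\gg X(\log X)^{-k}$. Each summand is $O(X^\eps)$, and a summand can be positive only if (i) and (ii) hold.
\end{proof}

\subsection{From matrices to angles}

Fix an admissible $\mathcal H$ of the size given by Proposition \ref{tuple_prop}, take $\eta=1$, and let $\gamma$ satisfy (i) and (ii). View $z_t=(1,t)\gamma$ as a Gaussian integer of norm $Q_\gamma(t)$. For $t,t'\in\mathcal H$, and with $n=n(\gamma)$ and $\nu=\nu(\gamma)$, we have
\begin{equation}\label{det}
\det(z_t,z_{t'})=t'-t,\qquad\langle z_t,z_{t'}\rangle=\frac{(\nu+tn)(\nu+t'n)+1}{n}>0 .
\end{equation}
For $t\ne t'$, the angle between $z_t$ and $z_{t'}$ is therefore acute and non-zero, and its sine is at most $|t-t'|/X$. So for large $X$, the vectors $z_t$ of prime norm generate at least $m$ distinct split prime ideals with norms in $(X,2X]$. Their angles lie in an arc of length $C_m/X$, where $C_m=\frac\pi2(\max\mathcal H-\min\mathcal H)$.

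Two of the vectors $z_t$, together with their labels $t$, determine $\gamma$. Hence each set of $m$ ideals arises from $O_m(1)$ matrices, and we obtain $X^{1-o(1)}$ sets. Taking $m=2$ and replacing $X$ by $X/2$ gives $G(X)\ll1/X$. The matching lower bound is \eqref{trivial}. This completes the proof of Theorem \ref{main_thm}.\qed

\section{Proof of Theorem \ref{E2_thm}}

Let $k$ be given by Proposition \ref{tuple_prop} for $m=2$, and let $K\ge k\prod_{p\le k}(1-1/p)^{-1}$ be an integer. Take any set of $K$ integers. For each prime $p\le k$ in turn, delete a residue class modulo $p$ containing the fewest remaining elements. At least $k$ elements survive, and any $k$ of them form an admissible set $\mathcal H$.

Let $\eta>0$. For all large $X$, Proposition \ref{tuple_prop} provides a matrix $\gamma$ and elements $t<t'$ of $\mathcal H$ such that $p_1=Q_\gamma(t)$ and $p_2=Q_\gamma(t')$ are prime. By (i) and \eqref{Qdef}, we have $X<p_1<p_2<(1+\eta)p_1$. By \eqref{det} and Lagrange's identity,
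\[
p_1p_2=\langle z_t,z_{t'}\rangle^2+(t'-t)^2 .
\]
There are only finitely many possible values of $h=t'-t$. So one of them occurs for arbitrarily large $X$, and hence for infinitely many integers $\langle z_t,z_{t'}\rangle$. Letting $\eta\to0$ along a sequence and applying the pigeonhole principle again, we find a single $h$ that works for every $\eta$. This $h$ lies in $\mathcal D$ and is a difference of two of the given integers.

Finally, let $\mathcal A\subset\Z$ be a set of maximal cardinality in which no two elements differ by a member of $\mathcal D$. We have just shown that $\#\mathcal A<K$. By maximality, for every integer $y>\max\mathcal A$ there is an $a\in\mathcal A$ with $y-a\in\mathcal D$. Thus $\mathcal D$ meets each of the intervals $[y-\max\mathcal A,\,y-\min\mathcal A]$. It therefore has bounded gaps and positive lower density.\qed

\end{document}
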